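\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\tor}[1]{\langle #1\rangle}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}

\title{Unbreakable Decomposition in Linear Time\\ with Polynomial Dependence on the Cut Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unbreakable decomposition is a standard tool for parameterized graph cut problems. For vertex cuts, the known constructions take time exponential in the cut-size parameter $k$. We remove this dependence while keeping the running time linear in the size of the graph. Given a graph with $n$ vertices and $m$ edges, our algorithm runs in deterministic time $k^{O(1)}n+O(m)$ and computes an $(O(k\log k),k)$-unbreakable tree decomposition with adhesion at most $6k+6$. The decomposition is compact and has the subtree unbreakability property. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm can replace the factor $\log k$ by a constant.
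\end{abstract}

\tableofcontents

\section{Introduction}

Many parameterized algorithms for cut problems first split the input graph into parts that no small cut can divide evenly, and then run a dynamic program over the parts. The splitting is formalized by \emph{unbreakable decomposition}.

A vertex set $X$ is \emph{$(q,k)$-unbreakable} in a graph $G$ if $\min\{|L\cap X|,|R\cap X|\}\le q$ for every vertex cut $(L,R)$ with $|L\cap R|\le k$. A $(q,k)$-unbreakable decomposition is a tree decomposition whose bags all have this property. Its \emph{adhesion} is the largest size of the intersection of two adjacent bags. One wants both $q$ and the adhesion to be close to $k$.

This paper computes such a decomposition in time linear in the graph and polynomial in $k$.

\paragraph{History.}
Cygan et al.~\cite{CLPPS} introduced the decomposition to solve \textsc{Minimum Bisection}. The optimal parameters, $q=k$ and adhesion $k$, were later achieved in time $k^{O(k)}n^{O(1)}$~\cite{CKLPPSW}. Our starting point is the theorem of Anand, Lee, Li, Long and Saranurak~\cite{ALLLS}, which gives unbreakability and adhesion $O(k/\eps)$ in randomized time $(k/\eps)^{O(k/\eps)}m^{1+\eps}$.

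That theorem has been improved twice. Korhonen~\cite{Kor} obtained the optimal parameters in deterministic time $k^{O(k^2)}n+O(m)$. Anand, Lee, Long and Saranurak~\cite{ALLS} obtained $q=5k$ and adhesion $4k$ in randomized time $\widetilde O(k^{O(k)}m)$. For the weaker notion of \emph{edge}-unbreakability, in which only edge cuts count, parameters $O(k)$ can now be achieved in time $2^{O(k)}n^{O(1)}$~\cite{Kum,AKW}.

\paragraph{Bottleneck.}
All these running times are exponential in $k$. To our knowledge, polynomial time has been achieved only for edge-unbreakability. Lokshtanov, Saurabh and Surianarayanan~\cite{LSS} obtain $q=(k+1)^5$. Li and Vaughn~\cite{LV} obtain near-linear time, as asked for in~\cite{ALLLS}, with $q$ and adhesion $O(k\log^2n\log\log n)$. We handle vertex cuts, and our $q$ is asymptotically smaller than both.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a graph $G$ and an integer $k\ge2$, computes in time $k^{O(1)}n+O(m)$ an $(O(k\log k),k)$-unbreakable decomposition of $G$ with adhesion at most $6k+6$.
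\end{theorem}

Like the decomposition of~\cite{ALLLS}, ours is compact and has the subtree unbreakability property. Depth $O(\log n)$ can be added at the cost of a factor $\log n$ in time and a constant factor in the parameters (Theorem~\ref{thm:detailed}). Table~\ref{tab} compares the constructions.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
Reference & Time & $q$ & Adhesion & Cuts & Det.?\\ \hline\hline
\cite{CLPPS} & $2^{O(k^2)}n^2m$ & $2^{O(k)}$ & $2^{O(k)}$ & vertex & yes\\ \hline
\cite{CKLPPSW} & $k^{O(k)}n^{O(1)}$ & $k$ & $k$ & vertex & yes\\ \hline
\cite{ALLLS} & $(k/\eps)^{O(k/\eps)}m^{1+\eps}$ & $O(k/\eps)$ & $O(k/\eps)$ & vertex & no\\ \hline
\cite{Kor} & $k^{O(k^2)}n+O(m)$ & $k$ & $k$ & vertex & yes\\ \hline
\cite{ALLS} & $\widetilde O(k^{O(k)}m)$ & $5k$ & $4k$ & vertex & no\\ \hline
\cite{Kum} & $2^{O(k)}n^{O(1)}$ & $2k$ & $2k$ & edge & yes\\ \hline
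\cite{LSS} & $n^{O(1)}$ & $(k+1)^5$ & $k$ & edge & yes\\ \hline
\cite{LV} & $\widetilde O(m+kn)$ & $k\log^{2+o(1)}n$ & $k\log^{2+o(1)}n$ & edge & no\\ \hline
\textbf{Thm~\ref{thm:main}} & $k^{O(1)}n+O(m)$ & $O(k\log k)$ & $6k+6$ & vertex & yes\\ \hline
\end{tabular}
\caption{Constructions of $(q,k)$-unbreakable decompositions. The last column says whether the algorithm is deterministic.}\label{tab}
\end{table}

The best exponential-time algorithms have $q=O(k)$, and one would like the same here. Bonnet's hardness theorem for treewidth~\cite{Bon} rules this out (Appendix~\ref{sec:hard}).

\begin{proposition}\label{prop:hard}
Unless $\mathrm P=\mathrm{NP}$, there is no constant $c$ for which a $(ck,k)$-unbreakable decomposition, of any adhesion, can be computed in time polynomial in $n$ and $k$.
\end{proposition}

We do not determine the best ratio $q/k$ achievable in polynomial time. A ratio $o(\sqrt{\log k})$ would improve the best known approximation for treewidth~\cite{FHL}.

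\section{Technical Overview}

Fix a set $B$ of \emph{root} vertices. A \emph{$K$-pocket} is a set $A\subseteq V\sm B$, not necessarily connected, with $|N(A)|\le K$. As in~\cite{ALLLS}, the main task is to compute one bag. For $K=O(k)$, we want a set $X\supseteq B$ such that
\begin{enumerate}
\item every component of $G-X$ has at most $3K/2$ neighbors, and
\item every $K$-pocket contains $O(K\log K)$ vertices of $X$.
\end{enumerate}
The constant $3/2$ is less than $2$, which lets us recurse on the components without the adhesion growing. Earlier algorithms search for a pocket that violates the second condition, and spend exponential time on that search. We bound all pockets at once, without finding them.

\paragraph{Small Pockets (Section~\ref{sec:small}).}
First consider pockets with $K^{O(1)}$ vertices. We give the vertices lengths so that every ball of small radius lies in a pocket with slightly more than $K$ neighbors. The lengths come from multiplicative updates along paths, in the style of~\cite{GK}. The key point is that the length added inside a pocket can be charged to paths that cross its neighborhood. So \emph{every} small $K$-pocket ends with total length $O(K)$.

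We round the lengths by region growing~\cite{LR,ENRS}. This costs the factor $\log K$; compare Lee's $O(\log k)$ bound for cutting a graph into pieces of size $k$~\cite{Lee}. We trim each region, much as in~\cite{SW}, so that the bound still holds pocket by pocket. A local search based on uncrossing (cf.~\cite{BFK}) then bounds the adhesion.

\paragraph{Large Pockets (Sections~\ref{sec:compress} and~\ref{sec:large}).}
Larger pockets are shrunk in rounds. A round replaces each component of $G-X$ by a cut sparsifier~\cite{KW,KK}. It then runs local flows with small sinks, as in~\cite{OZ,NSY}, from a deterministic family of seeds. Finally it applies the lean carving of~\cite{CKLPPSW,ALLLS} to the cuts found. By the argument behind isolating cuts~\cite{LP}, few of these cuts meet any one pocket, so every large pocket makes progress. For pockets of size at most $\nu$, the total time is $(K\log\nu)^{O(1)}m$.

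\paragraph{Linear Time (Section~\ref{sec:decomp}).}
This time bound is $k^{O(1)}m$ whenever $\nu\le2^{k^{O(1)}}$. It therefore suffices to start from a very weak decomposition, with $q=2^{k^{O(1)}}$. We obtain one by running Korhonen's algorithm twice, on graphs that are smaller than $G$ by an exponential factor. Shrinking a graph to pay for an exponential algorithm was used for treewidth in~\cite{KLS}. We then make the adhesions well-linked, an idea from~\cite{Kor} that is also used in~\cite{ALLS}, so that the bags can be refined independently.

\paragraph{Organization.}
Section~\ref{sec:prelim} gives definitions and the results that we use. Sections~\ref{sec:small}--\ref{sec:large} construct one bag, and Section~\ref{sec:decomp} constructs the decomposition. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are undirected, and $\|G\|=|V(G)|+|E(G)|$. All algorithms are deterministic and run on a word RAM. We write $N(A)$ for the set of neighbors of $A$ outside $A$, and $N[A]=A\cup N(A)$. The graph $G_A$ has vertex set $N[A]$ and the edges with an end in $A$. For a function $x$ on vertices, $x(A)=\sum_{v\in A}x(v)$.

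\paragraph{Vertex Cuts.}
A \emph{cut} is a pair $(L,R)$ with $L\cup R=V$ such that each edge lies inside $L$ or inside $R$. Its \emph{separator} is $L\cap R$, its \emph{size} is $|L\cap R|$, and its \emph{interior} is $L\sm R$. An \emph{$a$-cut} is a cut of size at most $a$. We allow $L\sm R$ and $R\sm L$ to be empty, which does not affect $(q,k)$-unbreakability for $q\ge k$. Any two cuts satisfy
\begin{equation}\label{eq:sub}
\size(L\cap L',R\cup R')+\size(L\cup L',R\cap R')=\size(L,R)+\size(L',R').
\end{equation}
A set $A$ defines the cut $(N[A],V\sm A)$. Any two sets $A,P$ satisfy
\begin{gather}
N(P\sm N[A])\subseteq (N(P)\sm A)\cup(N(A)\cap P),\label{eq:minus}\\
|N(P\sm N[A])|+|N(A\sm N[P])|\le|N(P)|+|N(A)|.\label{eq:posi}
\end{gather}
The \emph{adhesion} of a set $X$ is the maximum of $|N(C)|$ over the components $C$ of $G-X$.

\paragraph{Unbreakable Decomposition.}
Let $(T,\beta)$ be a rooted tree decomposition. For a node $t$, let $\sigma(t)$ be the intersection of $\beta(t)$ with the parent bag; it is empty at the root. Let $\alpha(t)$ be the union of the bags in the subtree of $t$, minus $\sigma(t)$. Let $G_t$ be $G[\alpha(t)\cup\sigma(t)]$ without the edges inside $\sigma(t)$.

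The decomposition is \emph{compact} if $G[\alpha(t)]$ is connected and $N(\alpha(t))=\sigma(t)$ for every non-root node $t$. It has \emph{subtree unbreakability} if each $\beta(t)$ is unbreakable in $G_t$, and hence also in $G$. The \emph{top node} of a vertex is the highest node whose bag contains it. A nonempty set that lies in some bag lies in the bag of the deepest of its top nodes.

\begin{theorem}[Korhonen~\cite{Kor}]\label{thm:kor}
An $(a,a)$-unbreakable decomposition with adhesion at most $a$ can be computed in time $(a+1)^{O(a^2)}n+O(m)$.
\end{theorem}

\paragraph{Torsos and Certificates.}
The \emph{torso} $G\tor Z$ is obtained from $G[Z]$ by making $N(C)$ a clique for each component $C$ of $G-Z$. Its cuts are exactly the restrictions to $Z$ of the cuts of $G$ with separator in $Z$. For $X\subseteq Z$, the components of $G\tor Z-X$ are the nonempty restrictions of the components of $G-X$, and they have the same neighborhoods.

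An \emph{$a$-certificate} of a graph is a spanning subgraph that is a union of $a+1$ forests and has the same $a$-cuts. Nagamochi and Ibaraki~\cite{NI} compute one in linear time. If $X$ has adhesion at most $a$ in a certificate, then deleting $X$ from the original graph leaves the same components with the same neighborhoods.

For each component $C$ of $G-Z$, choose $\min\{a+1,|N(C)|\}$ \emph{anchors} in $N(C)$. The \emph{anchor edges} of $C$ join each anchor to all other vertices of $N(C)$. Replacing the clique on $N(C)$ by these edges preserves the $a$-cuts. So an $a$-certificate of $G\tor Z$ can be found in time $O(a\|G\|)$.

\paragraph{Replacements and Covers.}
A cut $(L',R')$ is a \emph{$W$-replacement} of $(L,R)$ if it is no larger, $L\cap W\subseteq L'$, and $R\cap W\subseteq R'$. It \emph{lies in} $Z$ if its separator does. A set $Z\supseteq W$ is an \emph{$a$-cover} of $W$ if every $a$-cut has a $W$-replacement in $Z$. In that case, any $a$-cover of $W$ in $G\tor Z$ is also one in $G$.

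\begin{observation}[Gluing]\label{obs:glue}
Let $G$ be a union of subgraphs $G_i$ that pairwise meet only in $W$, and let $(L,R)$ be a cut. If $(L_i,R_i)$ is a $W$-replacement of the restriction of $(L,R)$ to $G_i$ for each $i$, then $(\bigcup L_i,\bigcup R_i)$ is a $W$-replacement of $(L,R)$ with separator $\bigcup(L_i\cap R_i)$.
\end{observation}
\begin{proof}
A vertex of $W\cap L$ belongs to $L_i$ whenever it belongs to $G_i$, and likewise for $R$. This gives the formula for the separator. Put $S=L\cap R$. Each $L_i\cap R_i$ contains $S\cap W\cap V(G_i)$, so it has at most $|(S\sm W)\cap V(G_i)|$ other vertices. Hence the union has at most $|S|$ vertices.
\end{proof}

\begin{theorem}[Kratsch and Wahlstr\"om~\cite{KW}; derandomized by Koana and Kumabe~{\cite[Theorem~1.2]{KK}}]\label{thm:kw}
Given a digraph and disjoint vertex sets $S,T$, one can compute in deterministic polynomial time a set of $O((|S|+|T|)^3)$ vertices that contains a minimum $(S',T')$-vertex cut for all $S'\subseteq S$ and $T'\subseteq T$.
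\end{theorem}

Given an undirected graph and a set $W$, attach a new source and a new sink to each $w\in W$. A cut that uses one of these can use $w$ instead. So Theorem~\ref{thm:kw} gives a set of size $O(|W|^3)$ that is an $a$-cover of $W$ for every $a$.

\section{Carving Small Pockets}\label{sec:small}

This section computes a bag that is good for all small pockets. Note that the bound $q_0$ below does not depend on $\nu$.

\begin{lemma}\label{lem:small}
Given a graph $H$, a root set $B$, and integers $K\ge8$ and $\nu\ge1$, one can compute in time $(K\nu)^{O(1)}\|H\|$ a set $X\supseteq B$ such that
\begin{enumerate}
\item each component of $H-X$ has at most $4K/3$ neighbors and at most $2K\nu$ vertices, and
\item each $K$-pocket with at most $\nu$ vertices contains at most $q_0=O(K\log K)$ vertices of $X$.
\end{enumerate}
\end{lemma}

Throughout the proof, $A$ is an arbitrary $K$-pocket with $|A|\le\nu$. It contains no vertex of degree above $\nu+K$, so we add all such vertices to $B$. Put
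\[
\eps=\tfrac1{20},\qquad \rho=(1+\eps)(K+1),\qquad \rho'=\rho/(1-\eps).
\]
Since $K\ge8$, we have $(1+\eps)\rho'\le4K/3$. Call $M\subseteq V\sm B$ \emph{cheap} if $|N(M)|+|M|/\nu\le\rho'$. Define
\[
r(W)=\min\{\,|L\cap R|+|L\sm R|/\nu:\ (L,R)\text{ a cut},\ W\subseteq L,\ B\subseteq R\,\}.
\]
The function $r$ is monotone, and it is submodular by~\eqref{eq:sub}. It satisfies $|W|/\nu\le r(W)\le|W|$ and $r(N[A])\le K+1$.

The value $r(W)$ is also that of a maximum flow from $W$ in the following network. Each vertex has capacity $1$. After passing through a vertex, flow may be absorbed there: any amount at a vertex of $B$, and up to $1/\nu$ elsewhere. A search for an augmenting path continues only from vertices outside $B$ whose sink is full, and there are at most $\nu|W|$ of these. So a maximum flow and a minimum cut can be found in time $(K\nu|W|)^{O(1)}$.

\subsection{Lengths}

A \emph{route} is a path whose vertices, except possibly the last, avoid $B$. It \emph{uses} all its vertices except the last. Given lengths $\ell$ on $V\sm B$, the length of a route is the total length of the vertices it uses. Let $\Ball_\ell(v,t)$ be the set of last vertices of routes from $v$ of length less than $t$.

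\begin{claim}\label{cl:len}
In time $(K\nu)^{O(1)}\|H\|$ we can find positive lengths $x$ such that $x(A)\le84K+1$ for every $A$, and $r(\Ball_x(v,\eps))\le\rho'$ for every $v\notin B$.
\end{claim}
\begin{proof}
Let $J=\lceil\log_2\nu\rceil+1$ and $t_j=2^j\nu$. Start with $\ell\equiv1$. In phase $j=1,\dots,J$, take each $v\notin B$ in turn, and repeat the following update while $r(\Ball_\ell(v,t_j))>\rho$.

Run Dijkstra's algorithm from $v$ until it has found the whole ball or more than $\rho\nu$ of its vertices. The set $W$ found has $r(W)>\rho$. Take a maximum flow from $W$ in multiples of $1/\nu$, and let $y(u)$ be the amount that starts at $u$. Then $y(W')\le r(W')$ for all $W'\subseteq W$. Consider the shortest route from $v$ to a vertex $u$ chosen with probability $y(u)/y(W)$, and let $f(w)$ be the probability that it uses $w$. Multiply each $\ell(w)$ by $1+f(w)$.

\emph{Running time.} If $f(w)>0$, then $\ell(w)<t_j$ before the update. So $\ell(w)\le2t_J$ always. Since $1+f\ge2^f$ for $f\in[0,1]$, summing over all updates gives
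\begin{equation}\label{eq:load}
\sum f(w)\le\log_2(2t_J)\le2J .
\end{equation}
We have $y(v)\le1$, so $f(v)\ge1/2$. Hence each $v$ causes at most $4J$ updates. A positive $f(w)$ is at least $(K\nu)^{-O(1)}$, so each length changes $(K\nu)^{O(1)}$ times and has $(K\nu)^{O(1)}$ bits.

\emph{Length of a pocket.} An update in phase $j$ raises $\ell(A)$ by the expected length that the route uses in $A$. This is at most $t_j$ times the probability that the route meets $A$. If $v\notin A$, that probability is at most $f(N(A))$. If $v\in A$, the route ends outside $N[A]$ with probability at least $1-(K+1)/\rho=1/21$, so $f(N(A))\ge1/21$. In both cases $\ell(A)$ grows by at most $21t_jf(N(A))$.

Let $\ell_j$ be the lengths after phase $j$, and put $x=\frac1J\sum_j\ell_j/t_j$. Let $F_i$ be the sum of $f(N(A))$ over the updates of phase $i$. By~\eqref{eq:load},
\[
x(A)\le\frac1J\sum_{j}\Big(\frac{|A|}{t_j}+21\sum_{i\le j}2^{i-j}F_i\Big)\le1+\frac{42}J\sum_iF_i\le1+84K .
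\]

\emph{Balls.} Lengths only grow, so $W_j=\Ball_{\ell_j}(v,t_j)$ has $r(W_j)\le\rho$. By Markov's inequality, each vertex of $\Ball_x(v,\eps)$ lies in at least $(1-\eps)J$ of the sets $W_j$. Let $U_i$ be the set of vertices that lie in at least $i$ of them. Submodularity gives
\[
(1-\eps)J\cdot r(\Ball_x(v,\eps))\le\sum_ir(U_i)\le\sum_jr(W_j)\le J\rho.\qedhere
\]
\end{proof}

\subsection{Rounding}

\begin{claim}\label{cl:round}
In time $(K\nu)^{O(1)}\|H\|$ we can find $Y\supseteq B$ such that each component of $H-Y$ lies in a cheap set, and $|Y\cap A|=O(K\log K)$ for every $A$.
\end{claim}
\begin{proof}
Choose an integer $g=O(\log K)$ such that $h=\eps/(4g)$ satisfies $2^{g-1}h\ge\rho'$. Initially $Y$ consists of $B$ and the vertices with $x(v)>h$. We maintain an induced subgraph $F$, initially $H-Y$.

While $F$ is nonempty, we first find a nonempty set $P_0\subseteq V(F)$ that lies in a cheap set and satisfies $|N_F(P_0)|\le2x(P_0)/h$. Pick $v\in V(F)$. Let $d(u)$ be the least total $x$-length of a $v$--$u$ path in $F$, counting both ends, and let $D_t=\{u:d(u)\le t\}$. Then $N_H[D_{\eps/2}]\subseteq\Ball_x(v,\eps)$. Take a cut that attains $r(N_H[D_{\eps/2}])$, and move the vertices of $D_{\eps/2}$ from its separator to its interior. The new interior is a cheap set $M\supseteq D_{\eps/2}$. There are three cases.
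\begin{itemize}
\item If $x(D_{\eps/2})\ge\rho'$, take $P_0=M\cap V(F)$.
\item If $N_F(D_{2h})=\emptyset$, take $P_0=D_{2h}$.
\item Otherwise $x(D_{2h})>h$ and $x(D_{2gh})<2^{g-1}h$. So $x(D_{(2i+2)h})\le2x(D_{2ih})$ for some $1\le i<g$. Let $t$ be uniform in $[2ih,(2i+1)h)$. A vertex $u$ is in $N_F(D_t)$ only if $d(u)-x(u)\le t<d(u)$. Hence the expectation of $|N_F(D_t)|$ is at most $x(D_{(2i+2)h})/h$, and some $D_t$ can serve as $P_0$.
\end{itemize}
Next, trim $P_0$: choose $P\subseteq P_0$ minimizing $|N_F(P)|-3x(P)/h$. This is a minimum cut problem on $(K\nu)^{O(1)}$ vertices. The minimum is negative, so $P\neq\emptyset$. Add $N_F(P)$ to $Y$, and delete $N_F[P]$ from $F$.

At the end, each component of $H-Y$ lies in one of the sets $P$. To bound $|Y\cap A|$, compare $P$ with $P\sm N_H[A]$. The choice of $P$ and~\eqref{eq:minus} give
\[
|N_F(P)\cap A|\le|N_H(A)\cap P|+3x(P\cap N_H[A])/h .
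\]
The sets $P$ are disjoint, and $x\le h$ on them. Summing over them and adding the initial vertices gives $|Y\cap A|\le4x(A)/h+4K=O(K\log K)$.
\end{proof}

\subsection{Reducing Adhesion: Proof of Lemma~\ref{lem:small}}

We maintain a family $\mathcal P$ of cheap sets that are pairwise disjoint and non-adjacent. It is initially empty. Put
\[
U=\bigcup\mathcal P,\qquad X=(Y\sm U)\cup N(U),\qquad \Psi=|X|+\eps\sum_{P\in\mathcal P}|N(P)| .
\]
A component of $H-X$ is either a component of some $H[P]$ or disjoint from $N[U]\cup Y$. Call the second kind \emph{leftover}. By Claim~\ref{cl:round}, each leftover component lies in a cheap set. We apply the following two moves until neither is possible.

\paragraph{Swallowing.}
Suppose a leftover component $C$ has $|N(C)|>(1+\eps)\rho'$. Choose $M$ with $C\subseteq M\subseteq V\sm B$ minimizing $|N(M)|+|M|/\nu$. Then $M$ is cheap. Replace each $P\in\mathcal P$ by $P\sm N[M]$, and add $M$ to $\mathcal P$.

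Since $C\subseteq M\sm N[P]$, we have $|N(M\sm N[P])|\ge|N(M)|$. By~\eqref{eq:posi}, no $|N(P)|$ increases. The new $X$ is contained in $(X\sm N[M])\cup N(M)$, and $N(C)\subseteq X\cap N[M]$. So $\Psi$ changes by at most $-|N(C)|+(1+\eps)\rho'<0$.

\paragraph{Trimming.}
Suppose $P'\subseteq P\in\mathcal P$ satisfies
\begin{equation}\label{eq:trim}
(1+\eps)|N(P')\cap P|+|Y\cap(P\sm P')|-\eps|N(P)\sm N(P')|<0 .
\end{equation}
Replace $P$ by $P'$. Then $|N(P')|<|N(P)|$, so $P'$ is cheap. The set $X$ gains only vertices of $N(P')\cap P$ and of $Y\cap(P\sm P')$. So $\Psi$ changes by at most the left side of~\eqref{eq:trim}. That expression is a nonnegatively weighted count of $N[P']$ plus a modular function of $P'$, so one minimum cut computation minimizes it.

\paragraph{Correctness.}
At the end, each component of $H-X$ has at most $(1+\eps)\rho'\le4K/3$ neighbors and at most $\rho'\nu$ vertices. Since~\eqref{eq:trim} fails for $P'=P\sm N[A]$, inclusion~\eqref{eq:minus} gives
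\[
\eps|N(P)\cap A|\le(1+\eps)|N(A)\cap P|+|Y\cap N[A]\cap P| .
\]
Summing over the disjoint sets $P$ gives $|X\cap A|=O(K+|Y\cap A|)=O(K\log K)$.

\paragraph{Running Time.}
Initially $\Psi\le|V(H)|$, and each move lowers $\Psi$ by at least $\eps$. Keep a queue of the leftover components and members of $\mathcal P$ that have not been tested since they last changed. All these sets have at most $2K\nu$ vertices, each of degree at most $\nu+K$. So a test or a move takes time $(K\nu)^{O(1)}$ and adds at most that many sets to the queue. This proves Lemma~\ref{lem:small}.\qed

\section{Compressing Components}\label{sec:compress}

A cut may pass through large components of $G-X$. The goal of this section is to replace those components by few vertices, in time nearly linear in their size.

\begin{lemma}[Compression]\label{lem:compress}
Let $a,\Lambda\ge2$. Suppose $X$ has adhesion at most $a$ and each component of $G-X$ has at most $\Lambda$ vertices. In time $(a\log\Lambda)^{O(1)}\|G\|$ one can compute an $a$-cover $Z$ of $X$ with adhesion at most $a$ such that
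\begin{equation}\label{eq:sparse}
|E\cap Z|\le a^{O(1)}\big(|E\cap X|+|N(E)|\big)\qquad\text{for every }E\subseteq V(G).
\end{equation}
\end{lemma}

\subsection{Seeds, Groups and Local Flows}

\begin{lemma}[Grouping]\label{lem:group}
Given $G$ and integers $a,s\ge1$, one can compute in time $O(a\|G\|)$
\begin{itemize}
\item a set of vertices called \emph{hubs};
\item \emph{groups}, which are sets of at most $2s$ vertices, such that each non-hub lies in exactly $a+1$ groups;
\item \emph{seeds}, which are connected sets of size in $(s,2s]$, such that each vertex lies in $O(a^2)$ seeds.
\end{itemize}
If a connected set $A$ with $|N(A)|\le a$ contains no seed, then it contains no hub and is covered by at most $3a^2$ groups. In particular, $|A|\le6a^2s$.
\end{lemma}
\begin{proof}
We run $a+1$ rounds. Each takes a rooted spanning forest of the graph without the earlier hubs, and processes it bottom-up. A vertex $v$ receives from each child a connected set of at most $s$ vertices containing that child. It packs these sets greedily into \emph{bundles} of size in $[s,2s)$, and passes the remainder together with $v$ to its parent. The groups of the round are the bundles and the sets left at the roots. If $v$ forms at least $a+1$ bundles, it becomes a hub. Each of the first $a+1$ bundles formed at $v$, together with $v$, is a seed.

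Let $A$ be as in the statement. If $A$ contained a hub, one of the $a+1$ seeds formed there would avoid $N(A)$ and so lie in $A$. Thus $A$ has no hub, and it lies in a single tree in every round. In some round, no vertex of $N(A)$ becomes a hub. Consider a bundle of that round that meets $A$. It either meets $N(A)$ or was formed at a vertex of $N(A)$. Indeed, otherwise it lies in $A$ and was formed at a non-hub of $A$, which gives a seed in $A$. So at most $a+a^2$ bundles and one root set cover $A$.
\end{proof}

\begin{lemma}[Local flow]\label{lem:flow}
Let $H$ be a union of $d$ forests. Suppose we have the output of Lemma~\ref{lem:group}, with parameters $a,s$, for some graph on $V(H)$. Given sets $B,W$ and integers $D,h\ge1$, call a cut $(L,R)$ of $H$ \emph{admissible} if $W\subseteq L$ and $R$ contains $B$ and all hubs.

In time $(adDh)^{O(1)}\cdot O(s+|W|)$ one can find a set $\Gamma$ with at most one vertex in each group, and do one of the following for the cost $D|L\cap R|+|\Gamma\sm R|$:
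\begin{itemize}
\item certify that every admissible cut has cost at least $Dh$, or
\item return the admissible cut of minimum cost that has the smallest $L$ and the largest $R$. It has size less than $h$, and $|L|=O(aDhs)$.
\end{itemize}
\end{lemma}
\begin{proof}
Give each vertex capacity $D$ and send flow from $W$. Vertices of $B$ and hubs absorb any flow that passes through them. Each vertex of $\Gamma$ can absorb one unit. The cost is then the cut capacity of this network.

Start with $\Gamma=\emptyset$. Call a vertex \emph{open} if it shares a group with a vertex of $\Gamma$. Search the residual graph from $W$ until the search passes through a vertex $v$ that is in $B$, is a hub, or is not open. If $v$ is neither in $B$ nor a hub, add it to $\Gamma$. Then augment by one unit. After $Dh$ augmentations, report the first outcome.

If a search fails before that, the flow is maximum for the current $\Gamma$. The reachable part of the residual graph gives the required cut, and its interior consists of open vertices.

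There are $O(aDhs)$ open vertices. The only other vertices that carry flow are hubs and vertices of $B$, and at most $h$ of these are saturated. A search stops as soon as it meets any further vertex. So it scans $O(|W|+d\cdot aDhs)$ arcs.
\end{proof}

\begin{corollary}\label{cor:trim}
Given $G$, $W$ and integers $a\ge2$ and $\mu\ge1$, one can compute in time $(a+|W|)^{O(1)}\|G\|$ a set $Z\supseteq W$ of size $(a+|W|)^{O(1)}\mu$ with the following property. Every $a$-cut $(L,R)$ for which all components of $G[L\sm R]$ have at most $\mu$ vertices has a $W$-replacement in $Z$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:group} to $G$ with $s=\mu$. Apply Lemma~\ref{lem:flow} to an $a$-certificate, with $B=\emptyset$, $D=3a^2|W|+1$ and $h=|W|+1$. The cut $(W,V)$ is admissible, so some cut $(L^*,R^*)$ is returned. Put $Z=L^*$.

Given $(L,R)$, first move the components of its interior that avoid $W$ to the other side. At most $|W|$ components remain, and none contains a seed. So the interior has no hub and fewer than $D$ vertices of $\Gamma$. The cut $(L\cup L^*,R\cap R^*)$ is admissible. By~\eqref{eq:sub}, the cut $(L\cap L^*,R\cup R^*)$ therefore costs at most as much as $(L,R)$, which is less than $D(|L\cap R|+1)$. Hence it is a $W$-replacement, and it lies in $Z$.
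\end{proof}

\subsection{Covers in Near-Linear Time}

The next proof follows the pattern of recursive understanding~\cite{KT,CCHPP}.

\begin{lemma}\label{lem:cover}
Given a graph $G$ with $n\ge2$ vertices, a set $W$ and $a\ge2$, one can compute in time $((a+|W|)\log n)^{O(1)}\|G\|$ an $a$-cover of $W$ with $O(|W|^3)$ vertices and adhesion at most $|W|$.
\end{lemma}
\begin{proof}
We first ignore the adhesion. Fix $\omega=(a+|W|)\lceil2+2\log_2n\rceil$ for the whole recursion, and a large constant $c$. Each recursive call will have at most $2/3$ of the vertices of its parent and at most $a$ more terminals. So $\omega$ bounds both the depth and the number of terminals.

While the current graph has $n'\ge\omega^{2c}$ vertices, put $s=\lfloor n'/\omega^c\rfloor$ and compute seeds with parameters $a,s$. There are $\omega^{O(1)}$ seeds. For each pair, test by augmenting paths whether some $a$-cut $(L,R)$ has one seed in $L$ and the other in $R$.
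\begin{itemize}
\item Suppose so, and let $|L|\le|R|$. Then $s<|L|\le2n'/3$. Recursively find an $a$-cover $Z_L$ of $(W\cup R)\cap L$ in $G[L]$. By Observation~\ref{obs:glue}, $Z=Z_L\cup R$ is an $a$-cover of $W$.
\item Otherwise, every $a$-cut has a side on which all components have at most $6a^2s$ vertices. Corollary~\ref{cor:trim} gives an $a$-cover $Z$ of $W$ with $|Z|\le n'/2$.
\end{itemize}
In both cases, continue with an $a$-certificate of the torso on $Z$. Once $n'<\omega^{2c}$, finish with Theorem~\ref{thm:kw}.

We may assume that the input is itself a certificate. Outside recursive calls, an iteration then takes time $\omega^{O(1)}n'$ and removes $n'/\omega^{O(1)}$ vertices. A recursive call on $L$ removes $|L|-O(\omega^3)\ge(1-1/\omega)|L|$ vertices. So the total number of vertices grows by a factor at most $(1-1/\omega)^{-1}$ from one depth to the next, and it is $O(n)$ at every depth. This proves the time bound.

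Now let $Z$ be the cover found, and suppose a component $C$ of $G-Z$ has $|N(C)|>|W|$. Choose $M$ with $C\subseteq M\subseteq V\sm W$ minimizing $|N(M)|$. Then $|N(M)|\le|W|$, so $Z'=(Z\sm M)\cup N(M)$ is smaller than $Z$. Consider a cut $(L,R)$ with separator in $Z$, say with $C\subseteq L\sm R$. The interior of $(L\cap N[M],R\cup(V\sm M))$ contains $C$ and avoids $W$, so this cut has size at least $|N(M)|$. By~\eqref{eq:sub}, the cut $(L\cup N[M],R\sm M)$ is a $W$-replacement of $(L,R)$, and it lies in $Z'$. So $Z'$ is again an $a$-cover. This step can be repeated $O(|W|^3)$ times, and each takes time $O(|W|\cdot\|G\|)$.
\end{proof}

\subsection{Redundant Components: Proof of Lemma~\ref{lem:compress}}

\begin{lemma}\label{lem:mark}
Given $G$, any set $X$ and $a\ge2$, one can \emph{mark} some components of $G-X$ in time $a^{O(1)}\|G\|$ so that
\begin{enumerate}
\item for each $Y\subseteq X$, at most $(a+1)^2|Y|$ marked components $C$ have $N(C)\subseteq Y$, and
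\item for each unmarked $C$ and each $a$-cut $(L,R)$, we have $N(C)\subseteq L$ or $N(C)\subseteq R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Repeat the following $a+1$ times. Form the graph on $X$ that consists of the anchor edges of the unmarked components, and compute an $a$-certificate of it. For each edge of the certificate, mark one of the components that contributed it in this round. Each certificate has at most $(a+1)|Y|$ edges inside $Y$, which gives the first property.

Suppose the second property fails for $C$ and $(L,R)$. Then an anchor edge of $C$ joins $L\sm R$ to $R\sm L$. So each of the $a+1$ certificates has such an edge, and the component marked for that edge meets $L\cap R$. These components are distinct, contradicting $|L\cap R|\le a$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Apply Lemma~\ref{lem:mark}. For each marked $C$, compute an $a$-cover of $N(C)$ in $G_C$ by Lemma~\ref{lem:cover}. Let $Z$ be the union of $X$ and these covers. Its adhesion is at most $a$. Given an $a$-cut, each unmarked component can be moved entirely to a side that contains its neighborhood. So $Z$ is an $a$-cover of $X$ by Observation~\ref{obs:glue}.

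A marked component $C$ that meets $E$ either meets $N(E)$ or has $N(C)\subseteq N[E]\cap X$. It contributes $O(a^3)$ vertices to $Z$. This gives~\eqref{eq:sparse}.
\end{proof}

\section{Carving Large Pockets}\label{sec:large}

We now reduce the dependence on $\nu$ in Lemma~\ref{lem:small} from polynomial to polylogarithmic.

\begin{lemma}\label{lem:large}
Given $G$, a root set $B$, and integers $K\ge8$ and $\nu\ge2$, one can compute in time $(K\log\nu)^{O(1)}\|G\|$ a set $X^*\supseteq B$ such that
\begin{enumerate}
\item each component of $G-X^*$ has at most $3K/2$ neighbors and at most $2^{(K\log\nu)^{O(1)}}$ vertices, and
\item each $K$-pocket with at most $\nu$ vertices contains $O(K\log K)$ vertices of $X^*$.
\end{enumerate}
\end{lemma}

As before, we first add the vertices of degree above $\nu+K$ to $B$.

\subsection{Shrinking Connected Pockets}

We maintain a set $X\supseteq B$ of adhesion at most $K$ and a number $\mu$ such that
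\begin{equation}\label{eq:inv}
|A\cap X|\le\mu\qquad\text{for every connected $K$-pocket $A$ with $|A|\le\nu$.}
\end{equation}
Initially $X=V$ and $\mu=\nu$. While $\mu>K^c$, for a large constant $c$, we run the following round.

\begin{enumerate}
\item Compute $Z$ by Lemma~\ref{lem:compress} with $a=K$, and a $2K$-certificate $H$ of $G\tor Z$.
\item Compute seeds in $G\tor X$ with parameters $K^2$ and $s=\lfloor\mu/(12K^4)\rfloor$. Below, ``seed'' refers to these.
\item Compute hubs and groups in $G\tor Z$ with parameters $K^2$ and $s'$. Here $s'=K^{O(1)}\mu$ is the bound~\eqref{eq:sparse} for $|E\cap X|=\mu$ and $|N(E)|=K^2$.
\item For each seed $W$, run Lemma~\ref{lem:flow} in $H$ with $D=3K^4+1$ and $h=K+1$.
\item For each returned cut $(L,R)$ in turn, \emph{carve} the current $X$. That is, find a smallest cut $(L',R')$ of $H$ with $X\cap L\subseteq L'\subseteq L$ and $R\subseteq R'$, and replace $X$ by $(X\sm L)\cup(L'\cap R')$.
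\item Decrease $\mu$ by $\lceil s/2\rceil$.
\end{enumerate}

\begin{claim}
The round preserves $B\subseteq X$ and keeps the adhesion of $X$ at most $K$.
\end{claim}
\begin{proof}
Consider one carving step. We have $B\cap L\subseteq L'\cap R'$, so $B$ stays in $X$. A new component of $H-X$ inside $L'\sm R'$ has at most $K$ neighbors. Any other new component is a component of $C\sm L'$ for an old component $C$. The cut $(L'\sm C,R'\cup N[C])$ satisfies the conditions imposed on $(L',R')$, so it is no smaller. By~\eqref{eq:sub}, the cut $(N[C]\cap R',(V(H)\sm C)\cup L')$ has size at most $|N(C)|$. Its interior is $C\sm L'$.

So the adhesion stays at most $K$ in $H$, and hence in $G\tor Z$. Since $Z$ has adhesion at most $K$, the same holds in $G$.
\end{proof}

In the next two claims, $X$ is the set at the start of the round. For a $K$-pocket $A$ of $G$, let $\hat A$ be the union of $A$ and the components of $G-X$ that meet $N(A)$. Then
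\[
\hat A\cap X=A\cap X,\qquad N(\hat A)\subseteq X\sm A,\qquad |N(\hat A)|\le K^2 .
\]
If $A$ is connected, then so is $\hat A$. A seed that meets $\hat A$ either lies in $A\cap X$ or meets $N(\hat A)$. So if $|A\cap X|\le K^{O(1)}\mu$, then only $K^{O(1)}$ seeds meet $\hat A$. In particular, only $K^{O(1)}$ seeds meet the interior of a returned cut.

\begin{claim}\label{cl:cong}
Each vertex lies in the interior of $K^{O(1)}$ returned cuts.
\end{claim}
\begin{proof}
Let $(L_1,R_1)$ and $(L_2,R_2)$ be returned for seeds $W_1\subseteq R_2$ and $W_2\subseteq R_1$. The cuts $(L_1\cap R_2,R_1\cup L_2)$ and $(L_2\cap R_1,R_2\cup L_1)$ are admissible for $W_1$ and $W_2$ respectively. By~\eqref{eq:sub} and symmetry, we may assume that the first is no larger than $(L_1,R_1)$. Then it costs no more, so $L_2\subseteq R_1$ by the maximality of $R_1$. Hence the two interiors are disjoint.

Now suppose $t$ interiors share a vertex. In each pair of these cuts, the interior of one meets the seed of the other. So $\binom t2\le tK^{O(1)}$.
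\end{proof}

\begin{claim}
The round preserves~\eqref{eq:inv}.
\end{claim}
\begin{proof}
Let $A$ be a connected $K$-pocket with $|A|\le\nu$. We first count the vertices that carving puts into $A$. Let $(L,R)$ be a returned cut. By its minimality, each vertex of $L$ is reached from the seed by a path of $H$ whose other vertices lie in the interior. So if $L$ meets $A$, then the seed meets $\hat A$ or the interior meets $N(\hat A)$. By Claim~\ref{cl:cong}, there are $K^{O(1)}$ such cuts. Hence only $K^{O(1)}$ vertices of $A$ lie in a separator $L'\cap R'$ of Step~5. For large $c$, this number is at most $s/4$.

It remains to show that at most $\mu-s$ other vertices of $A$ stay in $X$. This is clear if $|A\cap X|\le\mu/2$. Otherwise $A\cap X$ contains a seed $W$, because it is connected in $G\tor X$ and has at most $K^2$ neighbors there. It suffices to show that a cut is returned for $W$, since carving along it removes all of $W$ outside its separator.

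Take an $X$-replacement of $(N[A],V\sm A)$ in $Z$. Its interior avoids $N(\hat A)\subseteq X\sm A$, so each component of the interior lies inside or outside $\hat A$. Move those outside $\hat A$ to the other side. The set $\hat A\cap Z$ is connected in $G\tor Z$, has at most $K^2$ neighbors, and has at most $s'$ vertices. By Lemma~\ref{lem:group}, it contains no hub and at most $3K^4$ vertices of $\Gamma$. So our cut, restricted to $Z$, is admissible for $W$ and costs less than $D(K+1)$.
\end{proof}

\paragraph{Running Time.}
There are $O(K^4\log\nu)$ rounds. After a round, each component of $G-X$ either lies in an old one, or consists of $K^{O(1)}\nu$ vertices of $Z\sm B$ together with adjacent components of $G-Z$. So the largest component grows by a factor $(K\nu)^{O(1)}$ per round, and it always has $2^{(K\log\nu)^{O(1)}}$ vertices. Hence Step~1 takes time $(K\log\nu)^{O(1)}\|G\|$. There are $K^{O(1)}|V|/\mu$ seeds, and each takes time $K^{O(1)}\mu$ in Steps~4 and~5.

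\subsection{The Final Bag: Proof of Lemma~\ref{lem:large}}

Now $\mu\le K^c$. Compute $Z$ and $H$ once more. Let $A$ be any $K$-pocket with $|A|\le\nu$. Let $(L',R')$ be an $X$-replacement of $(N[A],V\sm A)$ in $Z$, and put $A'=L'\sm R'$. Then $A'$ is a $K$-pocket and $A'\cap X\subseteq A$.

Let $Q$ be a component of $G[A']$. Then $Q\cap X$ is connected in $G\tor X$. An edge of $G\tor X$ between different components of $G[A]$ has its ends in $N(C)$ for a component $C$ of $G-X$ that meets $N(A)$. There are at most $K^2$ such ends. So $|Q\cap X|\le K^2\mu$ by~\eqref{eq:inv}. By~\eqref{eq:sparse}, we get $|Q\cap Z|\le\nu_1$ for some $\nu_1=K^{O(1)}$.

Apply Lemma~\ref{lem:small} to $H$ with size bound $(q_0+1)\nu_1$, and call the result $Y$. It has adhesion at most $4K/3$ in $G$, and the components of $G-Y$ obey the required size bound as above. Any $q_0+1$ components of $G[A']$ restrict to a pocket of $H$ within the size bound. Therefore
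\[
|Y\cap A'|\le q_0 .
\]
However, $A$ and $A'$ may differ inside the components of $G-X$, and $Y$ may have many vertices there. We fix this with one more step.

\paragraph{Pulling $Y$ Towards $X$.}
Start with $F=Y\cap X$, and process the components $C$ of $G-X$ one at a time. Put $O=N(C)\sm F$. In $G_C-F$, find a smallest cut $(L_C,R_C)$ with $Y\cap C\subseteq L_C$ and $O\subseteq R_C$. Let $S_C$ be its separator. Also find $|S_C|$ disjoint paths from $Y\cap C$ to $O$, each meeting $O$ only in its last vertex. Then add to $F$ every vertex that has so far been the last vertex of $8$ paths. The output is
\[
X^*=F\cup\bigcup_CS_C .
\]
This step takes time $O(K\|G\|)$. The paths are disjoint outside $X$, and each vertex lies on at most $8$ of them.

\paragraph{Adhesion.}
Let $Q$ be a component of $G-X^*$. If $Q$ meets some $L_C\sm R_C$, then $Q\subseteq C$ and $N(Q)\subseteq S_C\cup(N(C)\sm O)$. Since $|S_C|\le|O|$, this gives $|N(Q)|\le K$.

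Otherwise $Q$ avoids $Y$, so it lies in a component $P$ of $G-Y$. Its neighbors in $Y\cap X$ belong to $N(P)\cap X$. Each other neighbor is the $S_C$-vertex of a path or the last vertex of $8$ paths. Such a path starts in $Y$, meets $N[P]$ and avoids $Y\cap X$. So it contains a vertex of $N(P)\sm X$, and there are at most $|N(P)\sm X|$ such paths. Hence $|N(Q)|\le\frac98|N(P)|\le3K/2$.

In both cases, $Q$ inherits the size bound.

\paragraph{Pockets.}
A path that meets $A'$ starts in $Y\cap A'$ or meets $L'\cap R'$. So there are at most $q_0+8K$ such paths, and $|X^*\cap A'|\le q_0+2(q_0+8K)$.

The set $E=A\sm L'$ avoids $X$ and has at most $2K$ neighbors. Each vertex of $X^*\cap E$ is the $S_C$-vertex of its own path. That path ends in $X$, so it meets $N(E)$. Hence $|X^*\cap E|\le16K$.

Since $A\subseteq A'\cup(L'\cap R')\cup E$, we get $|X^*\cap A|=O(K\log K)$. This proves Lemma~\ref{lem:large}.\qed

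\section{The Unbreakable Decomposition Algorithm}\label{sec:decomp}

We now prove the main result. It implies Theorem~\ref{thm:main}, since connected components can be treated separately.

\begin{theorem}\label{thm:detailed}
Given a connected graph $G$ and $k\ge2$, one can compute in deterministic time $k^{O(1)}n+O(m)$ an $(O(k\log k),k)$-unbreakable decomposition with adhesion at most $6k+6$ that
\begin{itemize}
\item is compact and has subtree unbreakability, and
\item has at most $n$ nodes and total bag size $O(kn)$.
\end{itemize}
In time $k^{O(1)}n\log n+O(m)$ one can obtain the same properties with adhesion $O(k)$ and depth $O(\log n)$.
\end{theorem}

We first replace $G$ by an $a$-certificate, where $a=O(k)$ bounds the adhesion of the output. Each tree edge of the output defines an $a$-cut, so the output is also a compact tree decomposition of the original graph. Adding edges preserves unbreakability. We may therefore assume that $m=O(kn)$.

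\subsection{Top-Down Recursion}

In the next lemma, we set $\alpha(t)=C_0$ and $\sigma(t)=N(C_0)$ for the root $t$.

\begin{lemma}\label{lem:top}
Given a graph $H$, integers $k,\nu\ge2$ and a nonempty set $C_0$ with $|N(C_0)|\le6k+6$, one can compute in time $(k\log\nu)^{O(1)}\|H_{C_0}\|$ a rooted tree decomposition of $H_{C_0}$ with the following properties.
\begin{enumerate}
\item Every node has $\sigma(t)=N(\alpha(t))\subsetneq\beta(t)$ and $|\sigma(t)|\le6k+6$.
\item If $A\subseteq\alpha(t)$ and $|N(A)|\le4k+3$, then $|A\cap\beta(t)|=O(k\log k)$, provided that $t$ is not the root or $|A|\le\nu$.
\item If $t$ is not the root, then $\alpha(t)$ is connected and has $2^{(k\log\nu)^{O(1)}}$ vertices, and $\beta(t)$ is $(O(k\log k),k)$-unbreakable in $H_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $K=4k+4$ and $a=3K/2=6k+6$. To process a set $C$, starting with $C_0$, choose a vertex $v\in C$ and apply Lemma~\ref{lem:large} to $H_C$ with root set $N(C)\cup\{v\}$. Use the size bound $\nu$ for $C_0$, and $|C|+1$ for all later sets. The result $X^*$ is the bag. Recurse on the components of $H_C-X^*$.

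Property~1 is immediate. Property~2 holds because $A\sm\{v\}$ is a $K$-pocket. For unbreakability, take a $k$-cut $(L,R)$ of $H_t$, named so that $|\sigma(t)\sm R|\le3k+3$. Then property~2 applies to $A=\alpha(t)\sm R$, and $|L\sm A|=O(k)$.

We choose the vertices $v$ so as to bound the depth. A \emph{stage} starts at a non-root set $C$. If $|C|<12a^2$, the remaining depth is less than $12a^2$. Otherwise compute seeds in $H[C]$ with parameters $a$ and $\lfloor|C|/(12a^2)\rfloor$, and select one vertex from each. This selects $O(a^4)$ vertices. Use a selected vertex as $v$ for as long as the current set contains one. A set that contains none has at most $|C|/2$ vertices by Lemma~\ref{lem:group}, and it starts a new stage. So the depth is $(k\log\nu)^{O(1)}$. The graphs $H_C$ at one depth are edge-disjoint, which gives the running time.
\end{proof}

With $C_0=V$ and $\nu=n$, this already gives time $(k\log n)^{O(1)}n+O(m)$. The next two subsections remove the factors of $\log n$.

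\subsection{A Weak Decomposition}

Put $\kappa=2k$, and call a number \emph{tame} if it is at most $2^{k^{O(1)}}$. We will choose a fixed number of tame parameters, one after another.

\begin{lemma}\label{lem:weak}
For some tame $\nu$, one can compute in time $k^{O(1)}n$ a $(\nu,\kappa)$-unbreakable decomposition of $G$ with adhesion at most $\kappa$.
\end{lemma}

We need four auxiliary lemmas. Call a rooted decomposition \emph{normal} if no three siblings $c$ have the same $\sigma(c)$, and for each non-root node $c$, every component of $G[\alpha(c)]$ has neighborhood exactly $\sigma(c)$.

\begin{lemma}\label{lem:normal}
A decomposition of a connected graph with adhesion at most $\kappa$ can be made normal, in time $k^{O(1)}$ times the input size, so that each new bag lies in an old one and the adhesion stays at most $\kappa$.

Suppose that a bag $\beta(t)$ of the result is $(\nu,\kappa)$-unbreakable, and add to it at most $\tau$ vertices of $\alpha(c)$ for each child $c$. The resulting set is $(\nu',\kappa)$-unbreakable, where $\nu'=\nu+\tau(\kappa+2(\nu+1)^\kappa)$. If $\nu$ and $\tau$ are tame, then so is $\nu'$.
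\end{lemma}
\begin{proof}
For each node $t$ and each component $C$ of $G[\alpha(t)]$ that meets $\beta(t)$, create a node with bag $N[C]\cap\beta(t)$. Its children are the nodes of the components of $C\sm\beta(t)$. This decomposition is compact. We build it bottom-up, storing each component with its at most $\kappa$ neighbors. A stored component is handled once more, at the deepest top node of these neighbors. Finally, place each family of siblings with a common adhesion set below a binary tree of new nodes whose bags equal that set.

For the second part, let $(L,R)$ be a $\kappa$-cut with $|L\cap\beta(t)|\le\nu$. If $\alpha(c)$ meets $L$, then it meets $L\cap R$, or else $\sigma(c)\subseteq L\cap\beta(t)$. At most $\kappa+2(\nu+1)^\kappa$ children qualify.
\end{proof}

\begin{lemma}\label{lem:lift}
Given a graph $H$ and a set $Z$, one can compute in time $k^{O(1)}\|H\|+k^{O(k^2)}|Z|$ a decomposition of $H$ with adhesion at most $\kappa$ and the following property. For each bag, each $\kappa$-cut with separator in $Z$ has a side with at most $\kappa$ vertices of that bag.
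\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:kor} to a $\kappa$-certificate of $H\tor Z$. The result is a decomposition of $H\tor Z$. So for each component $C$ of $H-Z$, some bag contains $N(C)$. If $|N(C)|\le\kappa$, attach a leaf with bag $N[C]$ there. Otherwise add $C$ to that bag.

A cut with separator in $Z$ has $N[C]$ inside one side, and the other side avoids $C$. This settles the new leaves. It also shows that a side with at most $\kappa$ vertices of an old bag gains no vertex in that bag.
\end{proof}

\begin{lemma}\label{lem:coarse}
For every tame $p$ there is a tame $\nu$ such that one can compute in time $k^{O(1)}n$ a $(\nu,\kappa)$-unbreakable decomposition of $G$ with $\sum_t|\sigma(t)|\le n/p$.
\end{lemma}
\begin{proof}
Let $s$ be a large tame number. Greedily choose a maximal family of disjoint connected sets of size $s$. The components of the rest have fewer than $s$ vertices. Contract each chosen set and each of these components to a vertex. Call the resulting graph $G'$, and let $Q$ be the vertices that come from chosen sets.

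Apply Lemma~\ref{lem:mark} to $G'$ and $Q$ with $a=\kappa$. The components of $G'-Q$ are single vertices. Let $Z$ consist of $Q$ and the marked vertices, so that $|Z|=O(k^2n/s)$. For a suitable $s$, Lemma~\ref{lem:lift} takes time $k^{O(1)}n$ on $G'$ and $Z$. In any $\kappa$-cut of $G'$, each separator vertex outside $Z$ can be moved to a side that contains its neighborhood. So the bags obtained are $(2\kappa,\kappa)$-unbreakable in $G'$.

Make this decomposition normal, and put $\tau=\kappa sp$. Going bottom-up, merge a node $c$ into its parent if its current bag has fewer than $\tau$ vertices outside $\sigma(c)$. At most $n/\tau$ non-root nodes survive. By Lemma~\ref{lem:normal}, all bags are $(\nu',\kappa)$-unbreakable in $G'$ for a tame $\nu'$.

Finally, undo the contractions. The total adhesion is at most $\kappa s\cdot n/\tau=n/p$. Given a $\kappa$-cut $(L,R)$ of $G$, the contracted sets that meet $L$ and those that meet $R$ form a $\kappa$-cut of $G'$. So the bags are $(s\nu',\kappa)$-unbreakable in $G$.
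\end{proof}

The individual adhesions in Lemma~\ref{lem:coarse} may be large. We use its bags only as pieces in which to compute a cover.

\begin{lemma}\label{lem:piece}
There is a tame $g$ such that the following holds for every tame $\nu$. Given a graph $P$ and a set $W$, one can compute in time $k^{O(1)}\|P\|+g|W|$ a set $Z\supseteq W$ with $|Z|\le g|W|$ that contains a $W$-replacement of every $\kappa$-cut with a side of at most $\nu$ vertices.
\end{lemma}
\begin{proof}
We may assume $W\neq\emptyset$. Apply Lemma~\ref{lem:top} to $C_0=V(P)$ with parameters $\kappa$ and $\nu$, and put $a=6\kappa+6$. For each bag, each cut in the statement has a side with $O(k\log k)$ vertices of that bag.

\emph{A decomposition with few nodes.} Select the root and the top nodes of the vertices of $W$, and close the selection under lowest common ancestors. Let $X$ be the union of the $O(|W|)$ selected bags. For each selected non-root node $t'$, let $t$ be its nearest selected proper ancestor, and let $c$ be the child of $t$ towards $t'$. Join $t$ and $t'$ through a new \emph{connector} node with bag $\sigma(c)\cup\sigma(t')$. The selected nodes and connectors form a tree $T'$.

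Each component of $P-X$ has tame size, and its neighborhood has at most $2a$ vertices and lies in a bag of $T'$. Assign the component to one such node. Let $Z_1$ be the $2a$-cover of $X$ from Lemma~\ref{lem:compress}. Add to each bag of $T'$ the vertices of $Z_1$ in the components assigned to it. This gives a tree decomposition of $P\tor{Z_1}$. Assign each edge of $P\tor{Z_1}$ to one bag containing it, and let $P^t$ be the resulting graph on the bag of $t$.

Let $W'$ be the union of $W$ and the connector bags. The graphs $P^t$ pairwise meet only in $W'$, and $\sum_t|W'\cap V(P^t)|=O(k|W|)$.

\emph{Each cut is local in each $P^t$.} Take a cut as in the statement, and let $(L,R)$ be an $X$-replacement of it in $Z_1$. Fix $t$. One side, say $L$, has $O(k\log k)$ vertices of $X\cap V(P^t)$. Let $E$ be the union of the components assigned to $t$ that meet $L$. At most $\kappa$ of them meet $L\cap R$, and the others have their neighborhoods in $L\cap X\cap V(P^t)$. So $|N(E)|=O(k^2)$. By~\eqref{eq:sparse}, we have $|L\cap V(P^t)|\le b$, where $b=k^{O(1)}$ does not depend on $\nu$.

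Work in $P^t$, and let $A$ be the union of the components of $P^t[L\sm R]$ that meet $W'$. The cut with interior $A$ and separator $N(A)\cup(W'\cap L\cap R)$ is a $W'$-replacement of the restriction of $(L,R)$. Each vertex of $N(A)$ is reached from $W'$ by a path with at most $b$ edges whose other vertices have degree at most $b$ in $P^t$.

Let $Z$ consist of $W'$ and all vertices reached by such paths, over all $t$. It has size $b^{O(b)}|W|$ and can be listed in that time. Observation~\ref{obs:glue} gives the required replacement.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weak}]
Let $s$ be a large tame number. Let $U$ consist of the vertices of degree above $s$ and one vertex from each seed of $G$, for parameters $2\kappa$ and $s$. Then $|U|\le k^{O(1)}n/s$.

Apply Lemma~\ref{lem:coarse} with $p=s$, and assign each edge to one bag containing it. This splits $G$ into pieces. Let $W$ be the union of $U$ and all the sets $\sigma(t)$. The pieces pairwise meet only in $W$, and $\sum_t|W\cap\beta(t)|\le|U|+2n/s$. Apply Lemma~\ref{lem:piece} to each piece, and let $Z$ be the union of the results. By Observation~\ref{obs:glue}, $Z$ is a $\kappa$-cover of $U$. Also $|Z|\le gk^{O(1)}n/s$. Since $g$ does not depend on $s$, we can choose $s$ so that these steps, and Lemma~\ref{lem:lift} on $G$ and $Z$, take time $k^{O(1)}n$. We output the decomposition from Lemma~\ref{lem:lift}.

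Let $(L,R)$ be a $\kappa$-cut with separator $S$. Let $(L',R')$ be a $U$-replacement with separator $S'\subseteq Z$. A component of $G[(L\sm R)\sm L']$ avoids $U$ and has its neighborhood in $S\cup S'$. So it has at most $24\kappa^2s$ vertices by Lemma~\ref{lem:group}. If its neighborhood lies in $S'$, move it to $L'\sm R'$. Each remaining component is adjacent to $S\sm S'$. That set avoids $U$, so at most $\kappa s$ components remain.

Now $|L\sm L'|\le\kappa+24\kappa^3s^2$. The symmetric moves give the same bound for $|R\sm R'|$. Since each bag has at most $\kappa$ vertices in $L'$ or in $R'$, it has a tame number of vertices in $L$ or in $R$.
\end{proof}

\subsection{Refining the Weak Decomposition}

We prove the first part of Theorem~\ref{thm:detailed}. Take the decomposition from Lemma~\ref{lem:weak} and make it normal. Call a set $Z$ \emph{closed} if every cut of $G$ has a $Z$-replacement in $Z$.

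We maintain a closed set $Z$, initially $V$, and the torso $H=G\tor Z$. For each component $C$ of $G-Z$ we will have $|N(C)|\le\kappa$, and we store a finished decomposition of $G_C$ whose root bag contains $N(C)$.

Visit the nodes $t$ bottom-up, and put $Z_t=Z\cap\alpha(t)$. Let $\tau=2^{ck}$ for a large constant $c$. Skip $t$ if $|Z_t|<\tau$ and $t$ is not the root. Otherwise process $t$ as described below, which leaves fewer than $\tau$ vertices of $Z$ in $\alpha(t)$. By Lemma~\ref{lem:normal}, there is a tame $\nu$ such that $Z_t$ is $(\nu,\kappa)$-unbreakable in $G$ whenever we reach a node $t$.

\paragraph{Splitting into Well-Linked Parts.}
Start with the single \emph{part} $A=Z_t$. It has $N_H(A)\subseteq\sigma(t)$. For a part $A$ with $Y=N_H(A)$, call a cut $(L,R)$ of $H_A$ \emph{bad} if
\[
|L\cap R|<\min\{|L\cap Y|,|R\cap Y|\}.
\]
If there is a bad cut, replace $A$ by the parts $A\sm R$ and $A\sm L$. We have $N_H(A\sm R)\subseteq(Y\sm R)\cup(L\cap R)$, which has fewer than $|Y|$ vertices. The same holds for $A\sm L$. So the splitting has depth at most $\kappa$, and at most $\kappa2^\kappa$ vertices of $Z_t$ lie in no final part. Let $Z'$ be $Z$ without the final parts.

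The set $Z'$ is closed. Indeed, let $(L,R)$ be a cut of $H_A$ for a final part $A$. It is not bad, so we may assume $|L\cap Y|\le|L\cap R|$. Then $(L\cap Y,V(H_A))$ is a $Y$-replacement in $Y$. By Observation~\ref{obs:glue}, every cut of $H$ has a $Z'$-replacement in $Z'$. Since $Z$ is closed, so does every cut of $G$.

To find a bad cut, note that $A\sm R$ defines a $\kappa$-cut of $H$, which extends to $G$. So one of $A\sm R$ and $A\sm L$ has at most $\nu$ vertices. Also, every $Y$-replacement of a bad cut is bad. We therefore apply Corollary~\ref{cor:trim} to $H_A$ and $Y$, with $a=\kappa$ and $\mu=\nu+\kappa$. The resulting torso has tame size, and Lemma~\ref{lem:cover} reduces a certificate of it to $O(k^3)$ vertices. There we compute a minimum cut for each pair of subsets of $Y$. The total time is $k^{O(1)}\|H_A\|+2^{O(k)}$.

\paragraph{Constructing the Bags.}
Let $C$ be a component of $G-Z'$ that meets $Z$. Then $C\cap Z$ is a component of a final part, so $|N(C)|\le\kappa$. Apply Lemma~\ref{lem:top} to $H$ and $C_0=C\cap Z$, with parameters $k$ and $\nu$.

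Each component $C'\subseteq C$ of $G-Z$ has a neighborhood that is a clique of $H$ and meets $C_0$. Let $u$ be the deepest new node for which $\alpha(u)$ meets $N(C')$. Then $N(C')\subseteq\beta(u)$, and we attach the stored decomposition of $G_{C'}$ below $u$.

After these attachments, each new set $\alpha(u)$ has gained exactly the components of $G-Z$ adjacent to it. So it is connected in $G$ and has neighborhood $\sigma(u)$. We store this decomposition for $C$. Once all such components $C$ are done, we set $Z\gets Z'$.

At the root, $Y=\emptyset$ and no cut is bad. So $Z'=\emptyset$, and we obtain a compact decomposition of $G$ with adhesion at most $6k+6$. Each node is the top node of some vertex. Hence there are at most $n$ nodes, and the total bag size is $O(kn)$.

\paragraph{Subtree Unbreakability.}
Let $u$ be a node created while processing $t$, and let $Z$ and $H$ be as they were then. Let $(L,R)$ be a $k$-cut of $G_u$, named so that $|\sigma(u)\sm R|\le|\sigma(u)|/2$. Put $A=\alpha(u)\sm R$. Then
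\[
|N_G(A)|\le k+|\sigma(u)|/2\le4k+3 .
\]
Suppose first that $u$ was the root of its call to Lemma~\ref{lem:top}. Then $|\sigma(u)|\le2k$, so $A$ defines a $\kappa$-cut of $G$. Hence $A$ or $\alpha(u)\sm L$ has at most $\nu$ vertices of $Z_t$. Both sets have at most $3k$ neighbors. After swapping $L$ and $R$ if necessary, we may assume in this case that $|A\cap Z|\le\nu$.

In all cases, take a $Z$-replacement $(L',R')$ of $(N[A],V\sm A)$ in $Z$, and put $A'=Z\sm R'$. Then $A'\subseteq A\cap Z\subseteq A'\cup(L'\cap R')$ and $|N_H(A')|\le4k+3$. By property~2 of Lemma~\ref{lem:top}, we have $|A'\cap\beta(u)|=O(k\log k)$. Since $\beta(u)\subseteq Z$, it follows that $|L\cap\beta(u)|=O(k\log k)$.

\paragraph{Running Time.}
Processing $t$ takes time $k^{O(1)}\|H_{Z_t}\|$, plus $2^{O(k)}$ if $t$ is not the root. It deletes from $H$ all but $2^{O(k)}$ vertices and edges of $H_{Z_t}$, and it creates $2^{O(k)}$ new edges. At the root it deletes everything. At any other node it deletes at least $\tau/2$ vertices, which pay for the terms $2^{O(k)}$ when $c$ is large. So the total time is $k^{O(1)}n$.\qed

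\subsection{Depth Reduction}

For the second part of Theorem~\ref{thm:detailed}, put $a=6k+6$ and recurse on connected sets $C$, starting with $V$. Apply the first part to $G_C$. Let $M=C$ at even depth and $M=N(C)$ at odd depth. Choose a bag $X$ such that each component of $G_C-X$ contains at most half of $M$; every tree decomposition has such a bag. Output the bag $X\cup N(C)\cup\{v\}$ for any $v\in C$, and recurse on the components that remain in $G_C$.

This bag is $(O(k\log k)+|N(C)|,k)$-unbreakable in $G_C$. A remaining component has at most $a+1+|N(C)|$ neighbors if the depth is even, and at most $a+1+|N(C)|/2$ if it is odd. By induction, $|N(C)|\le3(a+1)$ at even depth and $|N(C)|\le4(a+1)$ at odd depth.

The size of $C$ halves every two levels, so the depth is $O(\log n)$. The graphs $G_C$ on one level are edge-disjoint, so each level takes time $k^{O(1)}n$. The result is compact, and each node is the top node of its vertex $v$. This completes the proof of Theorem~\ref{thm:detailed}.\qed

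\section{Conclusion and Open Problems}\label{sec:concl}

Theorem~\ref{thm:detailed} shows that constructing an unbreakable decomposition needs no exponential dependence on $k$, even deterministically and in linear time, if one accepts a factor $\log k$ in the unbreakability. Several questions remain.
\begin{enumerate}
\item Can $O(k\log k)$ be lowered to $O(k\sqrt{\log k})$? The logarithm arises only in Claim~\ref{cl:round}.
\item The exponent of $k$ in our running time is large. Can the vertex version be solved in time $\widetilde O(m+kn)$ with polylogarithmic loss, as the edge version is in~\cite{LV}?
\item Can depth $O(\log n)$ and subtree unbreakability be obtained together in time $k^{O(1)}n+O(m)$?
\end{enumerate}

\appendix
\section{Connection to Treewidth Approximation}\label{sec:hard}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
We use the connection to treewidth noted in~\cite[Appendix~C]{ALLLS}. Suppose $G$ has treewidth at most $w$, and put $k=w+1$. By the standard separator property of treewidth, every set $X$ has a $k$-cut with at least $|X|/3$ vertices of $X$ in each side. So every bag of a $(q,k)$-unbreakable decomposition of $G$ has at most $3q$ vertices.

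A polynomial-time algorithm with $q=ck$ would therefore distinguish treewidth at most $w$ from treewidth above $6cw$, for $w\ge1$, by inspecting the largest bag. Bonnet~\cite[Theorem~1]{Bon} proved that, for every constant $r>1$, it is NP-hard to distinguish treewidth at most $w$ from treewidth above $rw$.
\end{proof}

\end{document}
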